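\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\vr}{\varrho}
\newcommand{\half}{\frac12}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The KP-I equation in $L^2$ and below]{Global Well-Posedness in $L^2$ for the Kadomtsev-Petviashvili I Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the KP-I equation on $\R^2$ is globally well-posed in $L^2$, for data of any size, and locally well-posed in $\dot H^{s,0}$ throughout the subcritical range $-\half<s\le0$. For $s<-\half$ we prove norm inflation.
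\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the KP-I initial value problem (IVP)
\begin{equation}\label{ivp}
\left\{\begin{array}{l}
\partial_tu+\partial_x^3u-\partial_x^{-1}\partial_y^2u+\partial_x(u^2)=0,\\
u(x,y,0)=\phi(x,y),\qquad (x,y)\in\R^2,\ t\in\R,
\end{array}\right.
\end{equation}
for a real valued function $u$. The equation describes long waves with a weak transverse modulation \cite{KP}. Reversing the sign of its third term gives KP-II. We write $(\xi,\mu,\tau)$ for the variables dual to $(x,y,t)$. The spaces $H^{s,0}$ and $\dot H^{s,0}$ have the norms $\|\langle\xi\rangle^s\hat\phi\|_{L^2}$ and $\||\xi|^s\hat\phi\|_{L^2}$.

For KP-II, Bourgain \cite{B} proved global well-posedness in $L^2$, and Hadac, Herr and Koch \cite{HHK} reached the critical space $\dot H^{-\half,0}$. Both proofs use Picard iteration. Molinet, Saut and Tzvetkov \cite{MST} showed that for KP-I iteration fails in every anisotropic Sobolev space. Colliander, Kenig and Staffilani \cite{CKS} therefore introduced a weight. Their main theorem is local well-posedness for small data in $E\cap P$, where
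$$E=\{\phi:\ \phi,\ \partial_x\phi,\ \partial_x^{-1}\partial_y\phi\in L^2\},\qquad P=\{\phi:\ y\phi\in L^2\}.$$
(The main estimate of \cite{CKS} turned out to be incorrect, and the theorem was proved in \cite{CIKS}.) Ionescu, Kenig and Tataru \cite{IKT} removed the weight and the smallness, obtaining global well-posedness in the energy space $E$. Local well-posedness in $H^{s,0}$ was then proved for $s\ge1$ by Guo, Peng and Wang \cite{GPW}, and for $s>\frac34$, with unconditional uniqueness, by Guo and Molinet \cite{GM}. The best result known to us is local well-posedness for $s>\half$, due to Guo \cite{G} and to Kinoshita, Sanwal and Schippa \cite{KSS}. Well-posedness in $L^2$ is stated as an open problem in \cite{GPW,G}.

Let us record the features of the equation that we need. Put
$$\cL=\partial_t+\partial_x^3-\partial_x^{-1}\partial_y^2,\qquad \om(\xi,\mu)=\xi^3+\mu^2/\xi,$$
and let $S(t)$ be the multiplier $e^{it\om}$. We call $v=\mu/\xi$ the \emph{slope} of $\zeta=(\xi,\mu)$. It is the symbol of $D=\partial_x^{-1}\partial_y$, and waves of slope $v$ travel along the lines $y+2vt=\text{const}$. If $\zeta_1+\zeta_2+\zeta_3=0$, then
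\begin{equation}\label{res}
\nu:=\frac{v_1-v_2}{\xi_3}=\frac{v_2-v_3}{\xi_1}=\frac{v_3-v_1}{\xi_2},\qquad
\Omega:=\sum_{i=1}^3\om(\zeta_i)=\xi_1\xi_2\xi_3(3-\nu^2).
\end{equation}
The equation is invariant under the scaling
\begin{equation}\label{scal}
u_\lambda(x,y,t)=\lambda^2u(\lambda x,\lambda^2y,\lambda^3t),
\end{equation}
which preserves the norm of $\dot H^{-\half,0}$. It is also invariant under the Galilean substitution
\begin{equation}\label{gal}
f\mapsto f(x+\theta y+\theta^2t,\ y+2\theta t,\ t),
\end{equation}
which preserves $\xi$ and $\tau-\om$ and adds $\theta$ to the slope.

Let $E^\infty=\{\phi:\partial_x^k\phi\in E\text{ for all }k\ge0\}$. By \cite[Theorem 1.1]{IKT}, each $\phi\in E^\infty$ gives a unique solution $u\in C(\R;E^\infty)$ of \eqref{ivp}, and its $L^2$ norm is conserved. We call these solutions \emph{smooth}. They satisfy $\partial_x^ku\in C(\R;L^4\cap L^\infty)$ for all $k$. As in \cite{IKT,GPW,G}, we say that \eqref{ivp} is \emph{locally well-posed} in $\cH$ if for each ball of $\cH$ there is $T>0$ such that the map $\phi\mapsto u$ extends from $E^\infty$ to a continuous map from the ball to $C([-T,T];\cH)$. The extension is unique by density. The problem is \emph{globally well-posed} if every $T$ is allowed.

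\begin{theorem}\label{global}
The IVP \eqref{ivp} is globally well-posed in $L^2(\R^2)$. More generally, it is globally well-posed in $H^{s,0}$ for every $s>-\frac1{38}$.
\end{theorem}

We deduce this from a local result in which decay at low frequencies may be traded for regularity at high frequencies.

\begin{definition}
The space $\cH^{a,s}$ has the norm $\|m_{a,s}(|\xi|)\hat\phi\|_{L^2}$, where $m_{a,s}(r)=r^{-a}$ for $r\le1$ and $m_{a,s}(r)=r^s$ for $r\ge1$. Thus $\cH^{0,s}=H^{s,0}$ and $\cH^{-s,s}=\dot H^{s,0}$.
\end{definition}

\begin{theorem}\label{local}
Let $0\le a<\half$ and $s>-\frac{1+2a}{6-4a}$. Then \eqref{ivp} is locally well-posed in $\cH^{a,s}$. In particular it is locally well-posed in $\dot H^{s,0}$ for all $-\half<s\le0$, and in $H^{s,0}$ for all $s>-\frac16$.
\end{theorem}

The homogeneous case follows because $a<\frac{1+2a}{6-4a}$ is equivalent to $(1-2a)^2>0$. Its lower limit $-\half$ cannot be improved.

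\begin{theorem}\label{ill}
Let $s<-\half$. There are smooth solutions $u_n$ and times $t_n\to0$ such that $\|u_n(0)\|_{\dot H^{s,0}}\to0$ and $\|u_n(t_n)\|_{H^{s,0}}\to\infty$. Hence \eqref{ivp} is ill-posed in both $\dot H^{s,0}$ and $H^{s,0}$.
\end{theorem}

Carles \cite{Ca} proved norm inflation in $H^{s,0}$ for $s<-1$, for both KP equations, and pointed out the gap between $-1$ and the scaling index.

\begin{remark}
We do not settle the endpoint $s=-\half$, the spaces $H^{s,0}$ with $-\half<s\le-\frac16$, or global existence for $s\le-\frac1{38}$. Our solutions are unique as limits of smooth solutions, and we make no claim of unconditional uniqueness. The smooth dependence on the data found in \cite{CKS,CIKS} is impossible in $H^{s,0}$, by \cite{MST}.
\end{remark}

Here is the idea of the proof in $L^2$. The obstacle is the resonant action of frequencies $|\xi|\lesssim1$ on a wave with $|\xi|\sim N\gg1$. In \cite{IKT} it is handled by cutting time into $N$ intervals, on each of which the wave is almost free. Summing over the intervals costs the half derivative in \cite{G,KSS}. However, \eqref{res} shows that the slopes of the two resonating waves differ by about $N$, so the waves cross in the $y$ direction, and do so only once. The low frequency mass must therefore be shared among the intervals. We make this precise through a local smoothing estimate for the nonlinear solution. It implies that the wave behaves like $N^{1/3}$ free pieces instead of $N$, while the energy estimates can afford almost $N^{1/2}$ pieces.

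Several ingredients are borrowed. The combination of Bourgain spaces with energy estimates is that of \cite{IKT}, and the basic trilinear inequality comes from \cite{CIKS,IKT}. Differences of solutions are measured near $H^{-\half,0}$ in \cite{G,KSS}. Smoothing in the $y$ direction for the linear flow appears in \cite{CKS}, and we prove its nonlinear version by Kato's method \cite{K}. The principle of proving transversality estimates for the nonlinear solution itself is prominent in the work of Ifrim and Tataru \cite{IT}. The main new step is Lemma \ref{key}, which converts local smoothing into a bound on the modulation.

We now introduce the spaces in which the solutions are estimated. Frequencies $M,N$ range over $2^{\Z}$, and $N_+=\max(N,1)$. We write $M\ll N$ for $M\le2^{-6}N$. A function \emph{has frequency $N$} if its Fourier transform is supported in $N/2\le|\xi|\le2N$. Let $f=\sum_Nf_N$, $f_N=P_Nf$, be a smooth Littlewood-Paley decomposition in $\xi$. Let $Q_L$, $L=1,2,4,\dots$, be a smooth dyadic decomposition in the \emph{modulation} $|\tau-\om|$, with $Q_1$ covering $|\tau-\om|\le2$. Set
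\begin{gather*}
\|f\|_{X^\sigma}=\|\langle\tau-\om\rangle^\sigma\hat f\|_{L^2},\qquad
\|f\|_X=\sum_LL^{\half}\|Q_Lf\|_{L^2},\\
\|f\|_{Y_L}^2=L\|f\|_{L^2}^2+L^{-1}\|\cL f\|_{L^2}^2 .
\end{gather*}
Given $N$, we divide the slopes into windows. For $\theta\in\frac N{100}\Z$ let $\Pi_\theta$ have symbol $\chi_0(100(v-\theta)/N)$, where $\chi_0\in C_0^\infty(-1,1)$ is real and $\sum_j\chi_0(\cdot-j)^2=1$. The local smoothing norm at frequency $N$ is
$$\|f\|_{\Gamma_\theta}^2=\sup\Big\{N\int_{|y+2ct-y_0|\le1}|f|^2\,dx\,dy\,dt:\ y_0\in\R,\ \tfrac N8\le|c-\theta|\le9N\Big\}.$$

Fix $0\le a<\half$ and parameters satisfying
\begin{equation}\label{par}
\begin{gathered}
\kappa=\frac{1-2a}{3-2a},\qquad s_0\le0,\qquad \kappa<2\beta<s_0+\half,\\
\delta=\tfrac1{100}\min(\kappa\beta,\,2\beta-\kappa),\qquad
0<\ep\le\tfrac1{100}\min(\delta\beta,\,s_0+\tfrac12-2\beta).
\end{gathered}
\end{equation}
Such a $\beta$ exists exactly when $s_0>-\frac{1+2a}{6-4a}$. Put $b=\half+\ep$, $b'=\half-\ep$ and $m_0=m_{a,s_0}$. Let $N_0$ be large in terms of these parameters. Implicit constants may depend on all of them.

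\begin{definition}
Fix $\chi\in C_0^\infty(-1,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,1]$. Let $0\le T\le1$. A function $w$ on $\R^2\times[0,T]$ is always identified with its extension $\chi(t)S(t-t_*)w(t_*)$, where $t_*$ is the point of $[0,T]$ closest to $t$. We set
$$\|w\|_{Z_N}=\|w_N\|_{L^\infty_tL^2}+N_+^{-\beta}\|w_N\|_{X^b}+\sup_\theta\|\Pi_\theta w_N\|_{\Gamma_\theta},$$
omitting the last term if $N<N_0$. A weight $m:2^{\Z}\to(0,\infty)$ is \emph{admissible} if $2^{-\half}\le m(2N)/m(N)\le C_m$ for all $N$ and some constant $C_m$. For such $m$,
$$\|\phi\|_{H(m)}^2=\sum_Nm(N)^2\|\phi_N\|_{L^2}^2,\qquad \|w\|_{Z(m)}^2=\sum_Nm(N)^2\|w\|_{Z_N}^2 .$$
\end{definition}

Section 2 contains the linear estimates. In Section 3 we prove the multilinear estimates and an a priori bound in $Z(m)$. Section 4 derives the three theorems from that bound.

\section{The Linear Estimates}

The following facts are standard \cite[Section 2.6]{T}. The $L^4$ bound comes from the Strichartz estimate $\|S(t)\phi\|_{L^4(\R^3)}\lesssim\|\phi\|_{L^2}$ of \cite{BS}.
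\begin{gather}
\|f\|_{L^\infty_tL^2}+\|f\|_{L^4}+\|f\|_{X^{1/2}}\lesssim\|f\|_X\lesssim\min(\|f\|_{X^b},\|f\|_{Y_L}),\label{emb}\\
\|\one_I(t)f\|_{X^\sigma}\lesssim\|f\|_{X^\sigma}\qquad(|\sigma|<\tfrac12,\ I\text{ an interval}),\label{cut}\\
\Big\|\chi(t)\Big(S(t)\phi+\int_0^tS(t-t')F(t')\,dt'\Big)\Big\|_{X^b}\lesssim\|\phi\|_{L^2}+\|F\|_{X^{-b'}}.\label{duh}
\end{gather}
Every $f\in X$ can be written as $\int e^{it\sigma}S(t)\phi_\sigma\,d\sigma$, with $\int\|\phi_\sigma\|_{L^2}d\sigma\lesssim\|f\|_X$ and without enlarging the spatial Fourier support. We refer to this as \emph{transference}.

If $\cL w=F$ on $[0,T]$, the extension of $w$ satisfies
\begin{equation}\label{ext}
\cL w=\one_{[0,T]}F+\mathcal E,\qquad \|\mathcal E_N\|_{X^k}\lesssim_k\|w_N\|_{L^\infty_tL^2}\quad\text{for all }k\ge0,
\end{equation}
because $\mathcal E$ is a sum of two free waves multiplied by smooth cutoffs.

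We turn to local smoothing. Fix a real Schwartz function $\varphi$ with $\varphi\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\varphi\subset[-1,1]$, and let $\Phi(y)=\int_{-\infty}^y\varphi^2$. Below, $A$ denotes any function $\Phi(y+2ct-y_0)$ with $N/8\le|c-\theta|\le9N$.

\begin{proposition}[local smoothing]\label{smoothing}
Let $g$ be real, with frequency $N\ge N_0$ and slopes $|v-\theta|\le N/100$.
\begin{itemize}
\item[(a)] If $\cL g=F$ on a time interval $I$, then
$$\|\one_Ig\|_{\Gamma_\theta}^2\lesssim\|g\|_{L^\infty_IL^2}^2+\sup_A\Big|\int_{\R^2\times I}AgF\Big|.$$
In particular $\|g\|_{\Gamma_\theta}\lesssim\|g\|_{X^b}$.
\item[(b)] $\|Ag\|_{X^{b'}}\lesssim\|g\|_{X^{b'}}+\|g\|_{\Gamma_\theta}$.
\item[(c)] If $\theta=0$, then $\|Dg\|_{\Gamma_0}\lesssim N\|g\|_{\Gamma_0}$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{gal} we may take $\theta=0$.

(a) Since $\partial_yg=\partial_xDg$, we have $\partial_t\int g^2dx=2\partial_y\int gDg\,dx+2\int gF\,dx$. Write $\varphi$ for $\varphi(y+2ct-y_0)$. Using $\int g\,\partial_x^{-1}g\,dx=0$ we obtain
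$$\frac d{dt}\int Ag^2=2c\int(\varphi g)^2-2\int(\varphi g)D(\varphi g)+2\int AgF .$$
The slopes of $\varphi g$ are at most $N/50$ in size, while $|c|\ge N/8$. So the first term on the right dominates the second, and we integrate in $t$. The last claim follows from the case $F=0$ by transference.

(b) Let $\eta$ be a Schwartz function with integral $1$ and $\operatorname{supp}\hat\eta\subset[-1,1]$. Given $L$, put $r=C_1N/L$ and $\eta_r=r^{-1}\eta(\cdot/r)$. Split $\Phi=\Phi*\eta_r+\Phi'_r$, and correspondingly $A=A_1+A_2$. The factor $A_1$ has frequencies $(\mu_0,\tau_0)=(\mu_0,2c\mu_0)$ with $|\mu_0|\le\min(2,1/r)$. It changes $\tau-\om$ by
$$2c\mu_0-2v\mu_0-\mu_0^2/\xi=O(N/r),$$
which is at most $L/10$ if $C_1$ is large. Next, $|\Phi'_r(y)|\lesssim\langle y/r\rangle^{-2}$ if $r\ge1$, and $|\Phi'_r(y)|\lesssim r\langle y\rangle^{-2}$ if $r\le1$. Summing over unit strips gives $\|A_2g\|_{L^2}^2\lesssim rN^{-1}\|g\|_{\Gamma_0}^2$. Therefore
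$$\|Q_L(Ag)\|_{L^2}\lesssim\sum_{L/4\le L'\le4L}\|Q_{L'}g\|_{L^2}+L^{-\half}\|g\|_{\Gamma_0}.$$
This proves (b), because $b'<\half$.

(c) On the Fourier support of $g$, the symbol $v/N$ agrees with a fixed $C_0^\infty$ function of $(\xi/N,\mu/N^2)$. So $N^{-1}Dg$ is the convolution of $g$ with a kernel bounded in $L^1(\R^2)$, and $\Gamma_0$ is translation invariant.
\end{proof}

\begin{remark}\label{finite}
Let $w$ be a smooth solution or the difference of two, with $w(0)\in H(m)$ and $m$ admissible. On $[0,1]$ we have $\|\cL w_N\|_{L^\infty_tL^2}\lesssim_{w,k}\min(N,N^{-k})$ for every $k$. Also $\|w\|_{Z_N}\lesssim\|w_N\|_{X^b}$, by part (a). Hence \eqref{duh} shows that $\|w\|_{Z(m)}$ is finite, is continuous in $T\in[0,1]$, and is $\lesssim\|w(0)\|_{H(m)}$ at $T=0$.
\end{remark}

We will localize to boxes. Given $N\ge N_0$ and $L\ge2$, put $R=N/L$. The \emph{boxes} are the sets
$$B=\{(x,y,t):\ |Lt-i|\le2,\ |y/R-j|\le2\},\qquad i,j\in\Z .$$
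Choose cutoffs $\chi_B(y,t)$ and $\tilde\chi_B(y,t)$ supported in $B$, obtained by translating and dilating two fixed smooth functions, with $\sum_B\chi_B=1$ and $\tilde\chi_B\chi_B=\chi_B$.

\begin{lemma}[localization]\label{box}
Let $f$ have frequency $M$, with $MN^2\ge L$, and let $L'\ge L$. If $\psi$ is $\chi_B$ or $\tilde\chi_B$, then
\begin{equation}\label{box1}
\|\psi f\|_{Y_{L'}}\lesssim L'^{\half}\big(\|f\|_{L^2(B)}+N^{-1}\|Df\|_{L^2(B)}\big)+L'^{-\half}\|\cL f\|_{L^2(B)}.
\end{equation}
If moreover $f$ has slopes $|v|\le8N$, then $\sum_B\|\psi f\|_{Y_{L'}}^2\lesssim\|f\|_{Y_{L'}}^2$.
\end{lemma}

\begin{proof}
We have $\cL(\psi f)=\psi\cL f+\psi_tf-2\psi_yDf-\psi_{yy}\partial_x^{-1}f$. Here $|\psi_t|\lesssim L$, $|\psi_y|\lesssim L/N$ and $|\psi_{yy}|\lesssim L^2/N^2\le LM$. Since $B$ is unbounded in $x$, also $\|\partial_x^{-1}f\|_{L^2(B)}\lesssim M^{-1}\|f\|_{L^2(B)}$. This gives \eqref{box1}. The last claim follows because the boxes have bounded overlap.
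\end{proof}

The next lemma expresses the fact that transversal waves cross only once.

\begin{lemma}[crossing]\label{cross}
Let $z$ have frequency $M\ge1/N$ and slopes $N/4\le|v|\le8N$. Let $f$ be supported in $-1\le t\le2$. Then
$$\sum_BL^2\|z\|_{L^2(B)}^2\|f\|_{L^2(B)}^2\lesssim\Big(1+\frac{1+M^{-1/2}}R\Big)\|z\|_{X^b}^2\|f\|_{\Gamma_0}^2 .$$
\end{lemma}

\begin{proof}
By transference we may take $z=S(t)\phi$. Only boxes in $|t|\le4$ contribute. Put $r=2M^{-1/2}$. Using a wave packet transform, we construct a positive measure $\pi$ of mass $\sim\|\phi\|_{L^2}^2$ on the set of lines $\ell=\{y+2ct=y_0\}$ with $N/8\le|c|\le9N$, such that
\begin{equation}\label{lines}
\int_J\int_\R|z(x,y,t)|^2dx\,dy\lesssim\pi\{\ell:\operatorname{dist}(y_0-2ct,J)\le r\}
\end{equation}
for $|t|\le4$ and all intervals $J$.

Let $z_\xi(y,t)$ be the Fourier transform of $z$ in $x$. Let $\eta\in L^2(\R)$ be the unit vector whose Fourier transform is a positive multiple of $\one_{|\mu|\le1/(2r)}$. Let $\eta_\xi^t$ be its image under the multiplier $e^{it\mu^2/\xi}$. For $|t|\le4$, $|y|\le r$ and $|\xi|\ge M/2$, the phase $y\mu+t\mu^2/\xi$ is at most $1$ in size on the support of $\hat\eta$. Hence $|\eta_\xi^t(y)|^2\gtrsim1/r$ there. With $c=\mu_0/\xi$, define
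$$W(\xi,\mu_0,y_0)=\Big|\int z_\xi(y,t)\,e^{-i\mu_0y}\,\overline{\eta_\xi^t(y+2ct-y_0)}\,dy\Big|^2 .$$
Up to unimodular factors, the integral is the inner product of two solutions of one Schr\"odinger equation, so $W$ does not depend on $t$. It vanishes unless $c$ is within $1/(rM)\le N/8$ of a slope of $z$. Let $\pi$ be the image of $W\,d\xi\,d\mu_0\,dy_0$ on the set of lines. By Plancherel's theorem in $\mu_0$, the image of $\pi$ under $\ell\mapsto y_1=y_0-2ct$ has density
$$C\iint|z_\xi(y,t)|^2\,|\eta_\xi^t(y-y_1)|^2\,dy\,d\xi .$$
This gives both the total mass of $\pi$ and \eqref{lines}.

By \eqref{lines}, $L\|z\|_{L^2(B)}^2$ is bounded by the measure of the lines passing within distance $r$ of $B$ in the $y$ direction. Fix such a line. Since $|c|/L\lesssim R$, all boxes that it passes in this way lie in a strip of width $O(R+r)$ around it. The sum of $L\|f\|_{L^2(B)}^2$ over these boxes is therefore $\lesssim L(1+R+r)N^{-1}\|f\|_{\Gamma_0}^2$. Now integrate with respect to $\pi$.
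\end{proof}

\section{The Multilinear Estimates}

The goal of this section is the following a priori bound.

\begin{theorem}\label{apriori}
Let $u_1,u_2$ be smooth solutions with $\|u_i\|_{Z(m_0)}\le\vr$ on $[0,T]$, $T\le1$. Assume that either
\begin{itemize}
\item[(i)] $w=u_1=u_2$ and $m$ is admissible, or
\item[(ii)] $w=u_1-u_2$ and $m(N)=N^{-\half}$.
\end{itemize}
If $\vr$ is small enough, then $\|w\|_{Z(m)}\lesssim\|w(0)\|_{H(m)}$. The constant and the smallness threshold depend on $m$ only through $C_m$.
\end{theorem}

We start from a known inequality. It is \cite[Lemma 3.1(a)]{GPW}, where it is deduced from \cite[Lemmas 5.1(a) and 5.2]{IKT}.

\begin{lemma}\label{LW}
Let $F_i\ge0$ be supported in $\{N_i/2\le|\xi|\le2N_i,\ |\tau-\om|\le2L_i\}$, where $N_i\in2^{\Z}$ and $L_i\ge1$. Then
$$\int_{\R^3}(F_1*F_2)F_3\lesssim\big(N_1N_2N_3+\max_iL_i\big)^{-\half}\prod_{i=1}^3L_i^{\half}\|F_i\|_{L^2}.$$
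\end{lemma}

In particular, if $f_i$ has frequency $N_i$, then
\begin{equation}\label{LWX}
\Big|\int f_1f_2f_3\Big|\lesssim(N_1N_2N_3)^{-\half}\prod_{i=1}^3\|f_i\|_X .
\end{equation}
The next estimate is familiar from KP-II \cite{HHK}. We check it for KP-I.

\begin{lemma}\label{bil}
If $f$ has frequency $M$, $g$ has frequency $N$ and $M\le N/16$, then $\|fg\|_{L^2}\lesssim(M/N)^{\half}\|f\|_X\|g\|_X$.
\end{lemma}

\begin{proof}
By transference and Cauchy-Schwarz it suffices to show that
$$\int_{|\xi_1|\sim M}\delta_0\big(\tau-\om(\zeta_1)-\om(\zeta-\zeta_1)\big)\,d\zeta_1\lesssim M/N,$$
where $\delta_0$ is the Dirac mass, $|\xi|\sim N$ and $|\xi_1|\le|\xi|/3$. By \eqref{gal} we may assume $\zeta=(\xi,0)$. Put $p=\xi_1(\xi-\xi_1)/\xi$, so that $|p|\sim M$ and $dp/d\xi_1\sim1$. Then $\om(\zeta_1)+\om(\zeta-\zeta_1)=\xi^3-3\xi^2p+\mu_1^2/p$. Integrating in $\mu_1$ leaves at most
$$C\int_{|p|\sim M}|p|^{\half}\,|\tau-\xi^3+3\xi^2p|^{-\half}\,dp\lesssim M/N.\qedhere$$
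\end{proof}

The norms $X$, $X^\sigma$ and $Y_L$ depend only on $|\hat f|$. So \eqref{LWX} and Lemma \ref{bil} also hold with absolute values inserted on the Fourier side.

For a symbol $n(\zeta_1,\zeta_2,\zeta_3)$, and with hats denoting spatial Fourier transforms, define
$$\Lambda_n(h_1,h_2,h_3)=\int_\R\int_{\zeta_1+\zeta_2+\zeta_3=0}n\prod_{i=1}^3\hat h_i(\zeta_i,t)\,d\zeta_1d\zeta_2\,dt .$$
We also set $\|h\|_{W_N}=\|h\|_{L^\infty_tL^2}+N_+^{-\beta}\|h\|_{X^{b'}}$.

\begin{lemma}\label{tri}
Let $h_i$ have frequency $N_i$, and put $\mathcal N=N_1N_2N_3$. If $0<\sigma\le\frac18$ and $|n|\le\langle\nu\rangle^{1-8\sigma}$, with $\nu$ as in \eqref{res}, then
\begin{equation}\label{triA}
|\Lambda_n|\lesssim\mathcal N^{-\half+4\sigma}\prod_{i=1}^3\|h_i\|_{X^{1/2-\sigma}}.
\end{equation}
When $\sigma=\ep$ we also have
\begin{equation}\label{triB}
|\Lambda_n|\lesssim\mathcal N^{-\half+4\ep}\,(\max_iN_i)_+^{2\beta}\prod_{i=1}^3\|h_i\|_{W_{N_i}}.
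\end{equation}
If $|n|\le1$, both estimates hold with $\langle\mathcal N\rangle$ in place of $\mathcal N$.
\end{lemma}

\begin{proof}
Suppose first that $h_i$ has modulation $\lesssim L_i$, and let $L^*=\max L_i$. Only frequencies with $|\Omega|\lesssim L^*$ contribute, so $\langle\nu\rangle^2\lesssim1+L^*/\mathcal N$ by \eqref{res}. Lemma \ref{LW} gives
\begin{equation}\label{block}
|\Lambda_n|\lesssim\mathcal N^{-\half+4\sigma}(L^*)^{-4\sigma}\prod_{i=1}^3L_i^{\half}\|h_i\|_{L^2},
\end{equation}
with $\langle\mathcal N\rangle$ allowed if $|n|\le1$. We apply this to the pieces $Q_{L_i}h_i$ and sum to obtain \eqref{triA}.

For \eqref{triB}, consider the pieces with, say, $L_1=\min L_i$. Choose a Schwartz function $\eta$ with $\operatorname{supp}\hat\eta\subset[-1,1]$ and $\int\eta^3=1$. By Poisson summation, the functions $\eta_j=\eta(L_1t-j)$ satisfy $\sum_j\eta_j^3=1$. Apply \eqref{block} to the three functions $\eta_jQ_{L_i}h_i$. We have $L_1^{1/2}\|\eta_jQ_{L_1}h_1\|_{L^2}\lesssim\|h_1\|_{L^\infty_tL^2}$, and we sum the other two factors in $j$ by Cauchy-Schwarz. The result is
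$$\mathcal N^{-\half+4\ep}(L^*)^{-2\ep}\|h_1\|_{L^\infty_tL^2}\|h_2\|_{X^{b'}}\|h_3\|_{X^{b'}},$$
which is summable in $L_1,L_2,L_3$.
\end{proof}

For the rest of the section we assume the hypotheses of Theorem \ref{apriori}, with $\vr\le1$ and $w(0)\in H(m)$. Put
\begin{gather*}
U=u_1+u_2,\qquad c_N=\|u_1\|_{Z_N}+\|u_2\|_{Z_N},\qquad e_N=\|w_N\|_{L^\infty_tL^2},\\
d_N=\|w\|_{Z_N},\qquad \tilde d_N=\sum_{N/4\le N'\le4N}d_{N'} .
\end{gather*}
Then $c_M\lesssim\vr M_+^{-s_0}$. Since $\beta-s_0<\half-\beta$, we also have
\begin{equation}\label{U}
\|U_M\|_{X^b}\lesssim\begin{cases}\vr M^a,&M\le1,\\ \vr M^{\half-\beta},&M\ge1,\end{cases}
\qquad\qquad\|U_{\le M}\|_{X^b}\lesssim\vr M_+^{\half}.
\end{equation}
The same bounds hold for $u_1$ and $u_2$. The equation gives better control of the high modulations of $U_M$.

\begin{lemma}\label{low}
Let $U_M^{>L}$ be the part of $U_M$ with $|\tau-\om|>L\ge2$. For every $k$,
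$$\|U_M^{>L}\|_X\lesssim_k\vr\big(M^{\half}M_+^{\frac32}L^{-\beta/8}+M_+L^{-k}\big).$$
\end{lemma}

\begin{proof}
Let $u$ be $u_1$ or $u_2$, and let $\sigma=\beta/8$. By \eqref{ext} and \eqref{cut} it suffices to show that
$$\|\partial_xP_M(u^2)\|_{X^{-1/2+\sigma}}\lesssim\vr M^{\half}M_+^{\frac32}.$$
The term $(u_{\le16M})^2$ contributes at most $CM\|u_{\le16M}\|_{L^4}^2\lesssim\vr^2MM_+$. In the remaining terms the two factors have comparable frequencies $N\gtrsim M$. By \eqref{triA}, those with $N\le1$ contribute $O(\vr^2M)$ in total. Those with $N\ge1$ contribute
$$\lesssim\vr^2M\sum_{N\ge1}(MN^2)^{-\half+4\sigma}N^{1-2\beta}\lesssim\vr^2M^{\half+4\sigma}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
On $[0,T]$ we have
$$\cL w_N=-\partial_xP_N(U_{\ll N}w)+\cR_N,$$
where $\cR_N=-\partial_xP_N((w-w_{\ll N})^2)$ in case (i), and $\cR_N=-\partial_xP_N((U-U_{\ll N})w)$ in case (ii). In the first term only the pieces $w_{N'}$ with $N/4\le N'\le4N$ matter.

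\medskip\noindent{\bf Step 1: the remainder.}
In both cases $\cR_N$ is a combination of terms $\partial_xP_N(U_{N_1}w_{N_2})$ with $N_1\sim\max(N,N_2)$. In case (i) we also have $N_2\gtrsim N$. Summing over the pairs that occur, let
$$G_N=\sum_{N_1,N_2}N\langle NN_1N_2\rangle^{-\half+4\ep}(N_1)_+^{2\beta}\,c_{N_1}d_{N_2}.$$
Lemma \ref{tri} gives, for $h$ of frequency $N$,
\begin{equation}\label{rem}
\|\cR_N\|_{X^{-b'}}\lesssim G_N,\qquad \Big|\int\cR_Nh\Big|\lesssim G_N\|h\|_{W_N}.
\end{equation}
In both cases $m(N)\lesssim(N_2/N)^{1/2}m(N_2)$ for these pairs. Let $N'=\min(N,N_2)$ and $N''=\max(N,N_2)$. Then $m(N)G_N\lesssim\vr\sum_{N_2}k(N,N_2)m(N_2)d_{N_2}$, where
$$k=(N'N'')^{\half}\ \text{ if }N''\le1,\qquad k=(N')^{4\ep}(N'')^{-\half-s_0+2\beta+8\ep}\ \text{ if }N''>1 .$$
By \eqref{par}, $\sum_{N,N_2}k<\infty$. Hence
\begin{equation}\label{Gsum}
\|mG\|_{\ell^2}\lesssim\vr\|md\|_{\ell^2}.
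\end{equation}
We will prove that
\begin{equation}\label{goal}
d_N\lesssim\|w_N(0)\|_{L^2}+\vr^{\half}\tilde d_N+G_N .
\end{equation}
Since $\|md\|_{\ell^2}$ is finite by Remark \ref{finite}, the theorem follows from \eqref{Gsum} and \eqref{goal}.

\medskip\noindent{\bf Step 2: bounded frequencies.}
If $N<N_0$, the $L^4$ estimate gives $\|\partial_xP_N(U_{\ll N}w)\|_{L^2}\lesssim\vr\tilde d_N$. Then \eqref{goal} follows from \eqref{cut}, \eqref{duh} and \eqref{rem}. From now on $N\ge N_0$.

\medskip\noindent{\bf Step 3: energy and local smoothing.}
Let either $P=P_N$ and $A=1$, or $P=\Pi_\theta P_N$ and $A$ as in Proposition \ref{smoothing}. Put $g=Pw$ and $h=\one_{[0,t]}Ag$, where $t\le T$. By \eqref{cut} and Proposition \ref{smoothing}(b), $\|h\|_{W_N}\lesssim d_N$. Since $A$ does not depend on $x$,
$$\int h\,\partial_xP(U_Mw)=\half\int h\,g\,\partial_xU_M+\int h\,\partial_x[P,U_M]w .$$
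The symbol of $P$ has gradient $O(1/N)$ in the variables $(\xi,v)$. For $M\ll N$, the two high frequencies differ by $O(M)$ in $|\xi|$, and by $O(|\nu|M)$ in slope according to \eqref{res}. So the right side is a form $\Lambda_n(U_M,w,h)$ with
$$|n|\lesssim\min(N,M\langle\nu\rangle)\le N^{8\ep}M^{1-8\ep}\langle\nu\rangle^{1-8\ep}.$$
By \eqref{triB} and \eqref{par}, the sum over $M\ll N$ is bounded by
$$\sum_{M\ll N}M^{\half-4\ep}N^{-1+16\ep+2\beta}c_M\,\tilde d_Nd_N\lesssim\vr N^{-\half-s_0+2\beta+12\ep}\,\tilde d_Nd_N\le\vr\,\tilde d_Nd_N .$$
We combine this with \eqref{rem}. For $A=1$ we use the energy identity. Otherwise we use Proposition \ref{smoothing}(a) on $[-1,2]$, applied to the extension of $g$ without the factor $\chi$. This gives
\begin{equation}\label{energy}
e_N^2+\sup_\theta\|\Pi_\theta w_N\|_{\Gamma_\theta}^2\lesssim\|w_N(0)\|_{L^2}^2+(\vr\tilde d_N+G_N)d_N .
\end{equation}

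\medskip\noindent{\bf Step 4: the modulation.}
Let $K=N^\delta$, and define $H$ by
\begin{equation}\label{eqH}
\cL w_N=-\one_{[0,T]}\,\partial_xP_N(U_{\le K}w)+H .
\end{equation}
By \eqref{ext}, \eqref{rem}, \eqref{triA} and \eqref{U},
\begin{equation}\label{H}
\begin{split}
\|H\|_{X^{-b'}}&\lesssim e_N+G_N+\vr\sum_{K<M\ll N}N(MN^2)^{-\half+4\ep}M^{\half-\beta}N^\beta\tilde d_N\\
&\lesssim e_N+G_N+\vr K^{-\beta/2}N^\beta\tilde d_N .
\end{split}
\end{equation}
We divide the modulations into three ranges. First,
$$\|Q_{\le N^\kappa}w_N\|_{X^b}\lesssim N^{\kappa b}e_N\le N^\beta e_N.$$
Next, Lemma \ref{bil} and \eqref{U} give $\|\partial_xP_N(U_{\le K}w)\|_{L^2}\lesssim\vr KN^{\half+\beta}\tilde d_N$. So by \eqref{eqH},
$$\|Q_{>K^3N}w_N\|_{X^b}\lesssim\|H\|_{X^{-b'}}+\vr N^{2\ep}K^{-\half}N^\beta\tilde d_N .$$
The range $N^\kappa<L\le K^3N$ is covered by Lemma \ref{key} below, and summing over it costs a factor $\sum_LL^\ep\lesssim N^{2\ep}$. Since $N^{2\ep}\le K^{\beta/2}\le K^{1/4}$, we conclude from \eqref{H} that
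$$N^{-\beta}\|w_N\|_{X^b}\lesssim e_N+G_N+\vr^{\half}\tilde d_N .$$
Together with \eqref{energy} this proves \eqref{goal}.
\end{proof}

It remains to prove the central estimate.

\begin{lemma}\label{key}
Let $N\ge N_0$, $K=N^\delta$ and $N^\kappa<L\le K^3N$. With $H$ as in \eqref{eqH},
$$L^{\half}\|Q_Lw_N\|_{L^2}\lesssim e_N+\|H\|_{X^{-b'}}+\vr^{\half}K^{-\frac14}N^\beta\tilde d_N .$$
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of dyadic $M$ with $K^{-2}L/N<M\le K$. Such $M$ satisfy $M\ge1/N$ and $MN^2\ge K^{-2}NL\ge L$. For $M\in\mathcal M$ let $z_M^\theta$ be the part of $U_M$ with Fourier support in
\begin{equation}\label{zset}
|\tau-\om|\le N^\kappa,\qquad N/4\le|v-\theta|\le8N .
\end{equation}
Put $z^\theta=\sum_{M\in\mathcal M}z_M^\theta$ and $g_\theta=\Pi_\theta w_N$. Then
\begin{equation}\label{eqg}
\cL g_\theta=-\one_{[0,T]}\big(z^\theta\partial_xg_\theta+F_\theta\big)+\Pi_\theta H,
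\end{equation}
where $F_\theta=\partial_x\Pi_\theta P_N(U_{\le K}w)-z^\theta\partial_xg_\theta$.

\medskip\noindent{\bf Part 1: the terms $F_\theta$.}
We claim that for functions $h_\theta$ of frequency $N$,
\begin{equation}\label{F}
\sum_\theta\Big|\int F_\theta h_\theta\Big|\lesssim\vr K^{-\frac14}N^\beta\tilde d_N\Big(\sum_\theta\|h_\theta\|_{Y_L}^2\Big)^{\half}.
\end{equation}
Normalize the last factor to be $1$ and define $h$ by $\hat h=(\sum_\theta|\hat h_\theta|^2)^{1/2}$. Then $\|h\|_X\lesssim1$ and $\|h\|_{L^2}\le L^{-1/2}$. Let $p_\theta$ be the symbol of $\Pi_\theta P_N$. For each $M\le K$, the function $F_\theta$ is bilinear in $(U_M,w)$, with symbol $in_\theta$, where
$$n_\theta=\xi\,p_\theta(\zeta)-q_\theta\,\xi_2\,p_\theta(\zeta_2),\qquad\zeta=\zeta_1+\zeta_2 .$$
Here $q_\theta=1$ if $M\in\mathcal M$ and $(\zeta_1,\tau_1)$ satisfies \eqref{zset}, and $q_\theta=0$ otherwise. By Cauchy-Schwarz in $\theta$, it suffices to bound the convolution integral of $|\hat U_M|$, $|\hat w|$ and $|\hat h|$ against $n=(\sum_\theta|n_\theta|^2)^{1/2}$. We always have $n\lesssim N$ and $\|U_M\|_X\lesssim\vr K^{1/2}$. The relevant part of $w$ has $X$ norm $\lesssim N^\beta\tilde d_N$, and we omit this common factor. There are four cases.

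\noindent{\bf Case A:} $M\le K^{-2}L/N$. We put $h$ in $L^2$ and use Lemma \ref{bil}. The total is $\lesssim\vr K^{1/2}\sum_M(MN/L)^{1/2}\lesssim\vr K^{-1/2}$.

\noindent{\bf Case B:} $M\in\mathcal M$ and $|\tau_1-\om(\zeta_1)|>N^\kappa$. By \eqref{LWX} and Lemma \ref{low} with $k$ large, each $M$ contributes
$$\lesssim M^{-\half}\|U_M^{>N^\kappa}\|_X\lesssim\vr\big(K^{\frac32}N^{-\kappa\beta/8}+KN^{\half-k\kappa}\big)\lesssim\vr K^{-1}.$$

\noindent{\bf Case C:} $M\in\mathcal M$, $|\tau_1-\om(\zeta_1)|\le N^\kappa$ and $|\nu^2-3|>1$. Then $|\Omega|\gtrsim MN^2$, which is much larger than $N^\kappa$. So $w$ or $h$ has modulation $\gtrsim MN^2$. We put that factor in $L^2$ and apply Lemma \ref{bil} to the other two. Each $M$ contributes
$$\lesssim N(M/N)^{\half}(MN^2)^{-\half}\vr K^{\half}=\vr K^{\half}N^{-\half}.$$

\noindent{\bf Case D:} $M\in\mathcal M$, $|\tau_1-\om(\zeta_1)|\le N^\kappa$ and $|\nu^2-3|\le1$. Let $v$ be the slope of $\zeta$. By \eqref{res}, $|v-v_2|\le4M$ and $N/2\le|v-v_1|\le5N$. If $n_\theta\ne0$, then $|v-\theta|\le N/50$. This happens for $O(1)$ values of $\theta$, and it forces $q_\theta=1$. Hence $n\lesssim M$. By Lemma \ref{bil}, each $M$ contributes $\lesssim\vr K^2N^{-1/2}$.

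Since $\mathcal M$ has $O(\log N)$ elements, \eqref{F} follows.

\medskip\noindent{\bf Part 2: good and bad boxes.}
Fix $\theta$ and use \eqref{gal} to move it to $0$. We drop the index $\theta$ from $g$ and $z$. For each box define
\begin{gather*}
\alpha_B=L^{\half}\big(\|g\|_{L^2(B)}+N^{-1}\|Dg\|_{L^2(B)}\big),\qquad
V_B=\sum_{M\in\mathcal M}\sigma_M\|\tilde\chi_Bz_M\|_{Y_L},\\
\sigma_M=\min\big((MN/L)^{\half},\,M^{-\half}\big).
\end{gather*}
We claim that
\begin{equation}\label{gB}
\|\tilde\chi_Bg\|_X\lesssim\alpha_B+r_B,\qquad\text{where }\ \|r_B\|_{\ell^2}\lesssim\|g\|_{X^b}.
\end{equation}
Indeed, for $L'>L$ the norms $\|\tilde\chi_BQ_{L'}g\|_{Y_{L'}}$ have $\ell^2$ sum $\lesssim L'^{1/2}\|Q_{L'}g\|_{L^2}$, by Lemma \ref{box}. For the rest of $g$, \eqref{box1} and the identity $Q_{\le L}g=g-Q_{>L}g$ give
$$\|\tilde\chi_BQ_{\le L}g\|_{Y_L}\lesssim\alpha_B+L^{\half}\big(\|Q_{>L}g\|_{L^2(B)}+N^{-1}\|DQ_{>L}g\|_{L^2(B)}\big)+L^{-\half}\|\cL Q_{\le L}g\|_{L^2(B)}.$$
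All terms but the first have $\ell^2$ sum $\lesssim\|g\|_{X^{1/2}}$. Now \eqref{gB} follows from \eqref{emb}.

Let $\gamma_\theta=L^{1/2}\|Q_Lg\|_{L^2}$ and $f=L\,\cL^{-1}Q_L^2g$. Then $\|f\|_{Y_L}\lesssim\gamma_\theta$, and by Lemma \ref{box},
\begin{equation}\label{dual}
\gamma_\theta^2=\sum_B\int g\,\cL(\chi_Bf),\qquad\sum_B\|\chi_Bf\|_{Y_L}^2\lesssim\gamma_\theta^2 .
\end{equation}
The operator $\cL$ is local in $(y,t)$, so any partial sum of $\sum_B\chi_Bf$ has $Y_L$ norm $\lesssim\gamma_\theta$. We sort the boxes into four classes.

\emph{Edge boxes} are those meeting $\{t=0\}$ or $\{t=T\}$. We use the trivial bound
\begin{equation}\label{triv}
\Big|\int g\,\cL(\chi_Bf)\Big|\le L^{\half}\|g\|_{L^2(B)}\|\chi_Bf\|_{Y_L}.
\end{equation}
These boxes contribute $\lesssim\mathbf e_\theta\gamma_\theta$, where $\mathbf e_\theta^2=L\int_{\operatorname{dist}(t,\{0,T\})\le4/L}\|g_\theta(t)\|_{L^2}^2\,dt$. Note that $\sum_\theta\mathbf e_\theta^2\lesssim e_N^2$.

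\emph{Bad boxes} are those contained in $\{0<t<T\}$ with $V_B>\vr^{1/2}K^{-1}$. By \eqref{triv} they contribute $\lesssim\vr^{-1/2}K\|V_B\alpha_B\|_{\ell^2}\gamma_\theta$.

\emph{Good boxes} are the other boxes contained in $\{0<t<T\}$, and \emph{outer boxes} are those disjoint from $\{0\le t\le T\}$. On these two classes we move $\cL$ onto $g$ and use \eqref{eqg}. The term $\Pi_\theta H$ contributes $\lesssim\|\Pi_\theta H\|_{X^{-b'}}\gamma_\theta$. The other two terms of \eqref{eqg} appear only on good boxes. The term $F_\theta$ contributes $\int F_\theta h_\theta$, where $h_\theta=\sum_{B\text{ good}}\chi_Bf$. For the main term, we apply either \eqref{LWX} or Lemma \ref{bil} to each $z_M$, and then \eqref{gB}:
$$\Big|\int z\,\partial_xg\,\chi_Bf\Big|=\Big|\int(\tilde\chi_Bz)\,\partial_x(\tilde\chi_Bg)\,(\chi_Bf)\Big|\lesssim V_B(\alpha_B+r_B)\|\chi_Bf\|_{Y_L}.$$
In the term containing $r_B$ we use that $B$ is good. Altogether,
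\begin{equation}\label{theta}
\gamma_\theta^2\lesssim\Big(\mathbf e_\theta+\|\Pi_\theta H\|_{X^{-b'}}+\vr^{\half}K^{-1}\|g_\theta\|_{X^b}+\vr^{-\half}K\|V_B\alpha_B\|_{\ell^2}\Big)\gamma_\theta+\Big|\int F_\theta h_\theta\Big|,
\end{equation}
with $\|h_\theta\|_{Y_L}\lesssim\gamma_\theta$.

\medskip\noindent{\bf Part 3: the crossing estimate.}
By \eqref{box1}, $\|\tilde\chi_Bz_M\|_{Y_L}$ is bounded by the sum of $CL^{1/2}\|z'\|_{L^2(B)}$ over the three functions $z'=z_M$, $N^{-1}Dz_M$ and $L^{-1}\cL z_M$. By \eqref{zset}, each of them has $X^b$ norm $\lesssim\|z_M\|_{X^b}$. By Proposition \ref{smoothing}(c), $g$ and $N^{-1}Dg$ have $\Gamma_0$ norm $\lesssim d_N$. Moreover $1/R\le K^3$, and $M^{-1/2}/R\le K^2M^{1/2}\le K^3$ for $M\in\mathcal M$. Lemma \ref{cross} therefore gives
$$\|V_B\alpha_B\|_{\ell^2}\lesssim K^{\frac32}d_N\sum_{M\in\mathcal M}\sigma_M\|z_M^\theta\|_{X^b}.$$
The sets \eqref{zset} have bounded overlap as $\theta$ varies. So by Minkowski's inequality and \eqref{U}, the $\ell^2_\theta$ norm of the right side is
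\begin{equation}\label{count}
\lesssim\vr K^2d_N\sum_{M\in2^{\Z}}\sigma_MM^a\lesssim\vr K^2d_N\Big(\frac NL\Big)^{\frac{1-2a}4}\le\vr K^2N^{\frac\kappa2}d_N .
\end{equation}
Here the sum is dominated by $M\sim(L/N)^{1/2}$, because $0\le a<\half$. The last inequality uses $L>N^\kappa$ and $(1-\kappa)(1-2a)=2\kappa$.

Finally we sum \eqref{theta} in $\theta$, using \eqref{F}, \eqref{count} and $\sum_\theta\gamma_\theta^2=L\|Q_Lw_N\|_{L^2}^2$. Since $K^3N^{\kappa/2}\le K^{-1}N^\beta$ by \eqref{par}, the lemma follows.
\end{proof}

\section{Proof of Theorems \ref{global}, \ref{local} and \ref{ill}}

Remark \ref{finite}, Theorem \ref{apriori} with $m=m_0$, and a continuity argument in $T$ have the following consequence. For each $C_*$ there is $\vr_*>0$ such that smooth solutions with $\|u_i(0)\|_{H(m_0)}\le\vr_*$ satisfy, on $[0,1]$,
\begin{align}
\|u_i\|_{Z(m)}&\lesssim\|u_i(0)\|_{H(m)}\qquad\text{for all admissible }m\text{ with }C_m\le C_*,\label{ap1}\\
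\|u_1-u_2\|_{L^\infty_t\dot H^{-1/2,0}}&\lesssim\|u_1(0)-u_2(0)\|_{\dot H^{-1/2,0}}.\label{ap2}
\end{align}
Negative times are handled by the symmetry $(x,t)\mapsto(-x,-t)$. We prove the local theorem first.

\begin{proof}[Proof of Theorem \ref{local}]
Take $s_0=\min(s,0)$ and $C_*=2^{|s|+2}$. Let $\phi_n\in E^\infty$ be a Cauchy sequence in $\cH^{a,s}$, with solutions $u_n$. It suffices to show that $u_n$ is Cauchy in $C([0,T];\cH^{a,s})$, for a time $T$ depending only on $a$, $s$ and $\sup_n\|\phi_n\|_{\cH^{a,s_0}}$. For $\lambda\le1$, the scaling \eqref{scal} satisfies
$$\|\phi_\lambda\|_{\cH^{a,s_0}}\le\lambda^{\half-\max(a,-s_0)}\|\phi\|_{\cH^{a,s_0}},$$
and the exponent is positive. So we may assume that $\|\phi_n\|_{H(m_0)}\le\vr_*$ and $T=1$.

The set $\{\phi_n\}$ is precompact in $\cH^{a,s}$. Hence it is bounded in $H(\vartheta m_{a,s})$ for some weight $\vartheta\ge1$ that tends to infinity as $N\to0$ and as $N\to\infty$. We may take $\vartheta$ to vary as slowly as we like. Since $a<\half$ and $s>-\half$, the weight $\vartheta m_{a,s}$ is then admissible with constant $C_*$. By \eqref{ap1}, the very low and very high frequencies of $u_n$ are small in $C([0,1];\cH^{a,s})$, uniformly in $n$. It remains to show that $P_Nu_n$ is Cauchy in $C([0,1];L^2)$ for each fixed $N$.

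Let $u_n^J$ be the solution with data $P_{\le J}\phi_n$, where $J\ge1$. By \eqref{ap2},
\begin{equation}\label{trunc}
\|u_n-u_n^J\|_{L^\infty_t\dot H^{-1/2,0}}\lesssim J^{-\half-s_0}
\end{equation}
uniformly in $n$. For fixed $J$, the data $P_{\le J}\phi_n$ form a Cauchy sequence in $H^{1,0}$. By \eqref{ap1} with $m(N)=N_+$, the solutions $u_n^J$ are bounded in $C([0,1];H^{1,0})$. The IVP is locally well-posed in $H^{1,0}$ by \cite[Theorem 1.1]{GPW}. Applying that theorem finitely many times, we see that $u_n^J$ is Cauchy in $C([0,1];H^{1,0})$. Letting $J\to\infty$ in \eqref{trunc} completes the proof.
\end{proof}

\begin{remark}
The limit $u$ solves the equation. If $s\ge0$, then $u_n^2\to u^2$ in $C_tL^1$, so $\partial_x(u_t+u_{xxx}+\partial_x(u^2))=u_{yy}$ in the sense of distributions, and the $L^2$ norm is conserved. In general, each $P_Nu_n$ converges in $L^2$ and is bounded in $X^b$, so it converges in $X$. By Lemma \ref{bil}, \eqref{triA} and \eqref{U}, the series $\sum_{N_1,N_2}P_N(P_{N_1}u_n\,P_{N_2}u_n)$ converges in $X^{-b'}$ uniformly in $n$. Its limit defines $P_N(u^2)$, and $\cL u_N=-\partial_xP_N(u^2)$ on the interval of existence.
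\end{remark}

\begin{proof}[Proof of Theorem \ref{global}]
Take $a=0$, so that $\kappa=\frac13$. If $s\ge0$, then $s_0=0$, and the time $T$ in the preceding proof depends only on $s$ and the $L^2$ norm. That norm is conserved, so the argument can be iterated up to any time.

Now let $-\frac1{38}<s<0$ and $s_0=s$. It suffices to bound the $H^{s,0}$ norm of a smooth solution on any bounded time interval in terms of $\|\phi\|_{H^{s,0}}$. We use the $I$-method \cite{CKSTT}. For large $J$, let $I$ have symbol $\iota(\xi)=\iota_0(|\xi|/J)$, where $\iota_0$ is smooth and nonincreasing, $\iota_0(r)=1$ for $r\le1$, and $\iota_0(r)=r^s$ for $r\ge2$. The weight $\iota$ is admissible and $m_0\lesssim\iota$. Therefore, if $\|Iu(0)\|_{L^2}$ is below a small constant independent of $J$, then \eqref{ap1} gives $\|u\|_{Z_N}\lesssim1/\iota(N)$ on $[0,1]$.

The increment of $\|Iu\|_{L^2}^2$ over $[0,t]$ is a constant multiple of $\Lambda_n(\one_{[0,t]}u,u,u)$, with $n=\sum_i\xi_i\iota(\xi_i)^2$. Let the three frequencies be $M\lesssim N\sim N'$. Then $|n|\lesssim M\iota(M)^2$, and $n=0$ unless $N\gtrsim J$. By \eqref{triB}, the increment is
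$$\lesssim\sum_{N\gtrsim J}\ \sum_{M\lesssim N}M\iota(M)\,(MN^2)^{-\half+4\ep}N^{2\beta}\iota(N)^{-2}\lesssim J^{-\half+2\beta+12\ep}.$$
So $\|Iu\|_{L^2}$ stays small for a time $\gtrsim J^{\half-2\beta-12\ep}$. Since $\|I\phi_\lambda\|_{L^2}\lesssim\lambda^{\half+s}J^{-s}\|\phi\|_{H^{s,0}}$ for $\lambda\le1$, smallness is achieved by scaling with $\lambda\sim J^{2s/(1+2s)}$. Undoing the scaling, we control the solution for a time $\gtrsim J^p$, where
$$p=\frac{6s}{1+2s}+\half-2\beta-12\ep .$$
As $s>-\frac1{38}$, we have $p>0$ when $2\beta$ is close enough to $\frac13$. Now take $J$ as large as needed.
\end{proof}

The last proof uses a transfer from high to low frequencies in the second Picard iterate, as in \cite{BT}. The a priori bound controls the rest of the solution.

\begin{proof}[Proof of Theorem \ref{ill}]
Fix $0<\alpha<\half\min(\half,|s+\half|)$ and take $a=-s_0=\half-\alpha$. Then \eqref{par} can be satisfied, and it gives $3\beta+28\ep<2\alpha$. Let $N$ be large and $\gamma=N^{-2\alpha}$. Choose $M$ so that $M^2N$ is comparable to a small constant. Define $\phi\in E^\infty$ by
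$$\hat\phi=\gamma M^{-1}\one_{\mathcal S\cup(-\mathcal S)},\qquad\mathcal S=[N,N+M]\times[0,MN].$$
Then $\|\phi\|_{L^2}\sim\gamma N^{1/2}$ and $\|\phi\|_{H(m_0)}\sim N^{-\alpha}$, so \eqref{ap1} applies to the solution $u$. Put
$$u^{(1)}=\chi(t)S(t)\phi,\qquad \phi^{(2)}=-\int_0^1S(1-t)\,\partial_x\big((u^{(1)})^2\big)\,dt .$$

\emph{The second iterate.} Let $\mathcal S'=\{M/16\le\xi\le M/8,\ |v-\sqrt3N|\le M\}$, a set of measure $\sim M^3$. For $\zeta\in\mathcal S'$, at least half of the points $\zeta_2\in\mathcal S$ satisfy $\zeta+\zeta_2\in\mathcal S$. For all such points, \eqref{res} gives $|\nu|=\sqrt3+O(M/N)$. Thus $|\Omega|\lesssim M^2N$, and we may assume $|\Omega|\le1$. There is then no cancellation in the integral, so $|\widehat{\phi^{(2)}}|\gtrsim\gamma^2MN$ on $\mathcal S'$. Hence
\begin{equation}\label{second}
\|\widehat{\phi^{(2)}}\|_{L^2(\mathcal S')}\gtrsim\gamma^2M^{\half}.
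\end{equation}

\emph{The error.} Let $\|f\|_*=\sum_{N'}N'^{-\half+4\ep}\|f_{N'}\|_{X^b}$. By \eqref{triA},
\begin{equation}\label{star}
\|\partial_xP_{N'}(fg)\|_{X^{-b'}}\lesssim N'^{\half+4\ep}\|f\|_*\|g\|_* .
\end{equation}
Apply \eqref{ap1} with $m(N')=N'^{-1/2}\max(1,N'/N)^3$. It gives
$$\|u\|_*+\|u^{(1)}\|_*\lesssim\gamma N^{\beta+4\ep},\qquad\|u_{>N^2}\|_*\lesssim\gamma N^{-2}.$$
At frequencies $N'\le N^2$ we estimate $u-u^{(1)}$ by \eqref{duh} and \eqref{star}. This yields $\|u-u^{(1)}\|_*\lesssim\gamma^2N^{2\beta+24\ep}$. A second use of \eqref{duh} and \eqref{star}, for the product $(u-u^{(1)})(u+u^{(1)})$, shows that for $M'\sim M$,
$$\|P_{M'}(u(1)-\phi^{(2)})\|_{L^2}\lesssim M^{\half}\gamma^3N^{3\beta+28\ep}=o(\gamma^2M^{\half}).$$
So \eqref{second} also holds for $u(1)$. Now rescale with $\lambda=1/M$ and put $t_N=M^3$. Then
$$\|u_\lambda(0)\|_{\dot H^{s,0}}\lesssim p_N:=\gamma(N/M)^{s+\half},\qquad\|u_\lambda(t_N)\|_{H^{s,0}}\gtrsim q_N:=\gamma^2 .$$
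As $N\to\infty$, the numbers $t_N$, $p_N$, $q_N$ and $p_N/q_N$ all tend to $0$.

\emph{Superposition.} Fix $N$, let $J=\lceil(p_Nq_N)^{-1}\rceil$, and set
$$\tilde u=\sum_{j=1}^Ju_\lambda(x+j\ell,y,t).$$
As $\ell\to\infty$, the error $\cL\tilde u+\partial_x(\tilde u^2)$ tends to $0$ in $L^1([0,t_N];L^2)$, while $\partial_x\tilde u$ stays bounded in $L^\infty$. Let $u'$ be the smooth solution with data $\tilde u(0)$. The $L^2$ energy estimate for $u'-\tilde u$ shows that $\|u'(t_N)-\tilde u(t_N)\|_{L^2}\to0$. The translates are asymptotically orthogonal. So for $\ell$ large,
$$\|u'(0)\|_{\dot H^{s,0}}\lesssim J^{\half}p_N\sim(p_N/q_N)^{\half},\qquad\|u'(t_N)\|_{H^{s,0}}\gtrsim J^{\half}q_N\sim(q_N/p_N)^{\half}.$$
Letting $N\to\infty$ proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} I. Bejenaru, T. Tao, \emph{Sharp well-posedness and ill-posedness results for a quadratic non-linear Schr\"odinger equation}, J. Funct. Anal. \textbf{233} (2006), 228--259.

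\bibitem{BS} M. Ben-Artzi, J.-C. Saut, \emph{Uniform decay estimates for a class of oscillatory integrals and applications}, Differential Integral Equations \textbf{12} (1999), 137--145.

\bibitem{B} J. Bourgain, \emph{On the Cauchy problem for the Kadomtsev-Petviashvili equation}, Geom. Funct. Anal. \textbf{3} (1993), 315--341.

\bibitem{Ca} R. Carles, \emph{Norm inflation and loss of regularity in negative Sobolev spaces for KdV and KP}, arXiv:2605.23698.

\bibitem{CIKS} J. Colliander, A. D. Ionescu, C. E. Kenig, G. Staffilani, \emph{Weighted low-regularity solutions of the KP-I initial-value problem}, Discrete Contin. Dyn. Syst. \textbf{20} (2008), 219--258.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Global well-posedness for KdV in Sobolev spaces of negative index}, Electron. J. Differential Equations (2001), no. 26.

\bibitem{CKS} J. Colliander, C. Kenig, G. Staffilani, \emph{Low regularity solutions for the Kadomtsev-Petviashvili I equation}, Geom. Funct. Anal. \textbf{13} (2003), 737--794.

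\bibitem{G} Z. Guo, \emph{Remark on the low regularity well-posedness of the KP-I equation}, arXiv:2408.14932.

\bibitem{GM} Z. Guo, L. Molinet, \emph{On the well-posedness of the KP-I equation}, arXiv:2404.12364.

\bibitem{GPW} Z. Guo, L. Peng, B. Wang, \emph{On the local regularity of the KP-I equation in anisotropic Sobolev space}, J. Math. Pures Appl. \textbf{94} (2010), 414--432; arXiv:0905.0039.

\bibitem{HHK} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941.

\bibitem{IT} M. Ifrim, D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi \textbf{11} (2023), e31.

\bibitem{IKT} A. D. Ionescu, C. E. Kenig, D. Tataru, \emph{Global well-posedness of the KP-I initial-value problem in the energy space}, Invent. Math. \textbf{173} (2008), 265--304; arXiv:0705.4239.

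\bibitem{KP} B. B. Kadomtsev, V. I. Petviashvili, \emph{On the stability of solitary waves in weakly dispersive media}, Soviet Phys. Dokl. \textbf{15} (1970), 539--541.

\bibitem{K} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg-de Vries equation}, Adv. Math. Suppl. Stud. \textbf{8} (1983), 93--128.

\bibitem{KSS} S. Kinoshita, A. Sanwal, R. Schippa, \emph{Improved well-posedness for quasilinear and sharp local well-posedness for semilinear KP-I equations}, arXiv:2408.16348.

\bibitem{MST} L. Molinet, J.-C. Saut, N. Tzvetkov, \emph{Well-posedness and ill-posedness results for the Kadomtsev-Petviashvili-I equation}, Duke Math. J. \textbf{115} (2002), 353--384.

\bibitem{T} T. Tao, \emph{Nonlinear Dispersive Equations: Local and Global Analysis}, CBMS Regional Conference Series in Mathematics \textbf{106}, Amer. Math. Soc., 2006.

\end{thebibliography}
\end{document}
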